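\documentclass{epl}
\usepackage{amsmath,amssymb}

\title{A lower bound on the entropy production rate of floaters in Navier--Stokes turbulence.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\shorttitle{Entropy production of floaters.}
\institute{}
\pacs{47.27.-i}{Turbulent Flows}
\pacs{47.27.ed}{Dynamical Systems Approaches}
\pacs{47.52.+j}{Chaos in fluid dynamics}

\begin{document}

\maketitle

\begin{abstract}
Particles on the free-slip surface of a randomly stirred three-dimensional Navier--Stokes fluid are proved to cluster exponentially fast. Their entropy falls at least at a rate $\sigma_0>0$ that is a power of the viscosity and is independent of the spectral cutoff. Neither SRB statistics nor global regularity is assumed, but the random force must act, however weakly, on all scales. At every cutoff the entropy rate converges to the sum of the Lyapunov exponents and to the Green--Kubo integral, and $\lambda_2\le-|\lambda_1|-\sigma_0$. For Gaussian flows, explicit upper and lower bounds on the rate are obtained at every correlation time.
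\end{abstract}

\section{Introduction}

The clustering of particles by turbulence is usually studied by measurement, by simulation, or with a synthetic velocity field. In this paper it is derived from the randomly forced Navier--Stokes equation (NSE). The particles are floaters, confined to the surface of an incompressible fluid. They follow the surface velocity ${\bf v}$, whose two-dimensional divergence $\omega=\nabla_2\cdot{\bf v}$ does not vanish.

Let the surface have unit area and let the concentration $n({\bf r},t)$ equal 1 at $t=0$. Clustering is registered by the entropy
\begin{equation}
S(t)=-\int d{\bf r}\;n\ln n .
\end{equation}
Falkovich and Fouxon (FF) \cite{FF} related $\dot S$ to the correlation $C_{div}(\tau)=\langle\omega(X_0,0)\,\omega(X_\tau,\tau)\rangle$ along trajectories $X_t$ with uniformly distributed starting points. Under Sinai--Ruelle--Bowen (SRB) statistics and decay of correlations they found
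\begin{equation}
\label{FF}
\lim_{t\to\infty}\langle\dot S\rangle=-\int_0^\infty d\tau\,C_{div}(\tau)=\lambda_1+\lambda_2 ,
\end{equation}
where $\lambda_1\ge\lambda_2$ are the Lyapunov exponents. Bandi, Goldburg and Cressman \cite{BGC} measured $-1.82\pm0.07$ Hz and $-2.4$ Hz for the first two members. Assuming SRB statistics, they compared these with $-1.7$ Hz taken from a simulation \cite{BDES}.

Equation~\ref{FF} does not say that floaters cluster. General arguments give only $\lambda_1+\lambda_2\le0$ \cite{Ruelle,FF}, and compressibility alone does not make the inequality strict: for tracers in a turbulent gas the sum is zero \cite{FM}. The exponents are known for Gaussian flows that are white in time \cite{LeJan}. At finite correlation time there are divergent series and an approximation for slow flows \cite{GM}, and a Lagrangian steady state has recently been constructed \cite{Kom}. For general stochastic equations, identities of Baxendale \cite{Bax} and of Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS1} express the sum through a stationary density. They can decide the sign for a given finite system, but do not by themselves bound it as the number of modes grows. The proof of Lagrangian chaos in \cite{BBPS2}, which needs hyperviscosity or a fixed cutoff in three dimensions, and the recent bounds of \cite{VP} concern volume-preserving motion, for which $\dot S=0$.

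It is shown here that eq.~\ref{FF} holds for floaters on the NSE at every spectral cutoff, with no SRB hypothesis, and that after an explicit transient
\begin{equation}
\label{head}
\langle S(t)\rangle\le-\sigma_0t ,
\end{equation}
with $\sigma_0>0$ independent of the cutoff. No earlier bound of this kind seems to be known.

\section{Model}

The fluid fills the layer $0\le z\le\pi$, is $2\pi$-periodic in $x$ and $y$, and has zero mean horizontal velocity and viscosity $0<\nu\le1$. Both horizontal boundaries are flat and free-slip, as in \cite{BDES}. By reflection, the velocity $u$ is a periodic divergence-free field with $u_x,u_y$ even and $u_z$ odd in $z$. Let $e_j$ be a real orthonormal basis of such fields with $\nabla^2e_j=-k_j^2e_j$, $k_j\ge1$, and put $\|u\|_m^2=\sum k_j^{2m}u_j^2$. Let $H_N$ be the span of the modes with $k_j\le N$, where $N\ge2$, and let $\Pi_N$ be the orthogonal projection onto it. With $B(u,w)=\Pi_N(u\cdot\nabla w)$ the NSE reads
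\begin{equation}
\label{NS}
du=F(u)\,dt+Q\,dW,\qquad F(u)=\nu\nabla^2u-B(u,u)+\Pi_Nf .
\end{equation}
Here $f$ is any smooth steady stirring force, and $Q\,dW=\sum_{k_j\le N}q_je_j\,dW_j$ with independent Brownian motions $W_j$. For a fixed integer $s\ge4$ and constants $0<c_1\le c_2$,
\begin{equation}
\label{q}
c_1k_j^{-s-1}\le q_j\le c_2k_j^{-s-1}.
\end{equation}
The random force may be arbitrarily weak compared with $f$. The letters $c,C$ denote positive constants that depend only on $s,c_1,c_2,f$, and never on $N$ or $\nu$.

For any field $h$ let ${\bf v}_h=(h_x,h_y)|_{z=0}$, and let ${\bf v}={\bf v}_u$. A floater obeys $\dot X={\bf v}(X,t)$. The matrix $M_t=\partial X_t/\partial X_0$ has singular values $\mu_1\ge\mu_2$ and determinant $J_t=\exp\int_0^t\omega(X_{t'},t')\,dt'$. Area is normalized to one. Since $n(X_t,t)=1/J_t$,
\begin{equation}
\label{SJ}
S(t)=\int dX_0\,\ln J_t,\qquad \int d{\bf r}\,\sqrt n=\int dX_0\,\sqrt{J_t}.
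\end{equation}
Angular brackets denote an average over the force and over a uniformly distributed $X_0$.

\medskip\noindent{\bf Theorem 1.} {\it There is a rate $\sigma_0=c\,\nu^{32s-26}$ such that, for every finite $N$, every initial velocity $u_0\in H_N$ and every $t\ge\max(1,\nu\|u_0\|_0^2)$,
\begin{equation}
\label{main}
\Big\langle\int d{\bf r}\,\sqrt{n({\bf r},t)}\Big\rangle\le e^{-\sigma_0t/2},\qquad
\big\langle\sqrt{\mu_2/\mu_1}\,\big\rangle\le e^{-\sigma_0t/2}.
\end{equation}
For $N=\infty$ and $\|u_0\|_s<\infty$ the same bounds hold when the averaged quantities are set to zero on realizations for which $\|u\|_s$ has blown up by time $t$.}

\medskip\noindent{\bf Theorem 2.} {\it For finite $N$ the pair $(u,X)$ has a unique stationary law. The limits $\lambda_i=\lim t^{-1}\ln\mu_i$ exist almost surely, are non-random, do not depend on $u_0$ or $X_0$, and satisfy
\begin{equation}
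\label{lyap}
\lambda_1+\lambda_2\le-\sigma_0,\qquad\lambda_1-\lambda_2\ge\sigma_0 .
\end{equation}
If the fluid is in its steady state, $C_{div}$ decays exponentially and eq.~\ref{FF} holds, with exponentially fast convergence.}

\section{Analysis}

This section proves eq.~\ref{main} at a fixed time $T\ge\max(1,\nu\|u_0\|_0^2)$ for finite $N$. The flow is compared with a perturbed flow in which a chosen floater follows the same path while its area element is dilated. The mean dilation is always one, because the total area is fixed. If extra dilation costs little probability, the typical area element must therefore be shrinking. The scales used are collected in table~\ref{scales}.

Several tools are borrowed. The balance between a gain and the cost of a drift is that of Bou\'e and Dupuis \cite{BD}. Fractional moments combined with a change of measure are used for disordered polymers \cite{GLT}, adapted cutoffs in gradient formulas \cite{Thal}, and short intervals of regularity in the ergodic theory of the NSE \cite{FR}.

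{\it Dilating an area element.} Give the floater an independent, uniformly distributed unit vector $\theta_0$, included in all averages, and put $\theta_t=M_t\theta_0/|M_t\theta_0|$. Let $\Phi$ be either $J_T$ or $J_T/|M_T\theta_0|^2$. These are the Jacobians of the diffeomorphisms $X_0\mapsto X_T$ and $\theta_0\mapsto\theta_T$, so $\langle\Phi\rangle=1$. The second is at least $\mu_2/\mu_1$. By eq.~\ref{SJ} it suffices to bound $\langle\sqrt\Phi\rangle$.

Let $h(t)\in H_N$ be adapted (determined by the past) and absolutely continuous, with $h(0)=0$ and
\begin{equation}
\label{jet}
{\bf v}_h(X_t)=0,\qquad\nabla_2{\bf v}_h(X_t)=\alpha_t\,\theta_t^\perp\otimes\theta_t^\perp .
\end{equation}
Put $\gamma=Q^{-1}[\dot h-F(u+h)+F(u)]$ and
\begin{equation}
A=\int_0^T\alpha\,dt,\qquad\Gamma=\int_0^T|\gamma|^2dt,\qquad L=A-\int_0^T\gamma\cdot dW-\tfrac12\Gamma ,
\end{equation}
and suppose that $\Gamma<\infty$ almost surely. The field $u+h$ solves eq.~\ref{NS} with $W$ replaced by $W+\int\gamma\,dt$. By eq.~\ref{jet} it produces the same $X_t$ and the same $M_t\theta_0$ as $u$, and it multiplies $J_T$ by $e^A$. Thus it turns $\Phi$ into $\Phi e^A$. Girsanov's theorem, applied to $\gamma$ stopped when $\int|\gamma|^2dt$ reaches $j$, gives $\langle\Phi e^L1_{\Gamma<j}\rangle\le\langle\Phi\rangle$. Letting $j\to\infty$,
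\begin{equation}
\label{weight}
\langle\Phi e^L\rangle\le1 .
\end{equation}

{\it Intervals of regularity.} The perturbation will be applied only when the flow is smooth, so such times must be shown to be frequent. It\^o's formula and Young's inequality give
$d\|u\|_0^2\le(-\frac32\nu\|u\|_1^2+C/\nu)\,dt+d{\cal M}$,
where the martingale ${\cal M}$ has quadratic variation $d[{\cal M}]\le4c_2^2\|u\|_1^2\,dt$. With $\beta=\nu/4c_2^2$, the inequality $\langle\exp(\beta{\cal M}-\frac12\beta^2[{\cal M}])\rangle\le1$ yields
$\langle\exp(\beta\nu\int_0^T\|u\|_1^2dt)\rangle\le\exp(\beta\|u_0\|_0^2+CT)\le e^{CT}$.
Take $G=C/\nu\ge1$ with a large constant. By Jensen's inequality,
\begin{equation}
\label{energy}
\Big\langle\exp\Big(G^{-2}\int_0^T\|u\|_1^2\,dt\Big)\Big\rangle\le e^{T/2}.
\end{equation}

Now measure time from any stopping time. Let $d\zeta=(\nu\nabla^2\zeta+\Pi_Nf)dt+Q\,dW$ with $\zeta(0)=0$, and let $Z=\sup_{t\le\nu}\|\zeta\|_s$, which is independent of the past. The mean of $\zeta$ has $H^s$ norm at most $Ct$. An increment of its Gaussian part over a time $\delta$ has mean square $H^s$ norm at most $C\sum_jk_j^{-2}\min(\delta,1/\nu k_j^2)\le C\sqrt{\delta/\nu}$. Kolmogorov's criterion in the variable $t/\nu$ gives $\langle Z^8\rangle\le C$. The constant in $G$ is chosen so large that $Z\le G$ with probability at least $1/2$.

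The standard product and Agmon inequalities are, for integer $m\ge1$,
\begin{equation}
\label{product}
\|B(u,w)\|_{m-1}\le C\big(\|u\|_{L^\infty}\|w\|_m+\|w\|_{L^\infty}\|u\|_m\big),\qquad
\|u\|_{L^\infty}^2\le C\|u\|_1\|u\|_2 .
\end{equation}
Put $Y_m=\|u-\zeta\|_m^2+Z^2$ and $\Lambda(t)=\nu^{-1}\int_0^t\|u\|_{L^\infty}^2dt'$. The equation for $u-\zeta$ contains no noise. Its $H^m$ energy estimate is $\dot Y_m+\nu Y_{m+1}\le(C\dot\Lambda+\nu)Y_m$ for $1\le m\le s$. Hence, as long as $t\le\nu$ and $\Lambda(t)\le1$,
\begin{equation}
\label{gron}
Y_m(t)+\nu\int_{t'}^tY_{m+1}\,dt''\le CY_m(t'),\qquad0\le t'\le t .
\end{equation}

Suppose that $\|u(0)\|_1\le G$ and $Z\le G$. Agmon's inequality, eq.~\ref{gron} with $m=1$ and the Cauchy--Schwarz inequality give $\Lambda(t)\le CG^2t^{1/2}\nu^{-3/2}$. By continuity, $\Lambda\le1/2$ up to the time $t_*=c\nu^3/G^4\le\nu/8$. Averaging eq.~\ref{gron} at level $m+1$ over $t'\in[t/2,t]$, and then using it at level $m$, gives $Y_{m+1}(t)\le CY_m(t/2)/\nu t$ for $m<s$. After $s-1$ iterations,
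\begin{equation}
\label{smooth}
\|u(t_*)\|_s\le R\equiv CG(\nu t_*)^{-(s-1)/2},\qquad R\ge1 .
\end{equation}
So from any state with $\|u\|_1\le G$, eq.~\ref{smooth} holds with probability at least $1/2$.

{\it A single pulse.} Restart time at a stopping time at which $\|u\|_s\le R$. A perturbation is needed that obeys eq.~\ref{jet} and returns exactly to zero before the flow can become rough.

Let $D_Xh=({\bf v}_h(X),\nabla_2{\bf v}_h(X))\in\mathbb R^6$. The six fields
\[
\begin{array}{lll}
(\cos y,0,0),&(\sin y,0,0),&(\sin x\cos z,\,0,\,-\cos x\sin z),\\
(0,\cos x,0),&(0,\sin x,0),&(0,\,\sin y\cos z,\,-\cos y\sin z)
\end{array}
\]
lie in $H_2$, and $D_0$ maps them to the six coordinate vectors. Their translates define a linear map $E_X:\mathbb R^6\to H_2$, smooth in $X$, with $D_XE_X=1$.

The pulse is timed by a clock that accelerates when the flow roughens:
\begin{equation}
\psi(t)=\frac K\nu\int_0^t(R^2+\|u\|_s^2)\,dt',\qquad\chi=1-|2\psi-1| .
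\end{equation}
It ends when $\psi=1$. For a large constant $K$, its duration is at most $\nu/KR^2\le t_*$, and $\Lambda\le C/K\le1$ throughout. Let $U^2$ be the maximum of $R^2+\|u\|_s^2$ during the pulse. Equation~\ref{gron} with $m=s$ gives $U^2\le C(R^2+Z^2)$. Hence $\langle U^8\rangle\le CR^8$, conditionally on the past.

For $0<a\le1$ define $h=\chi\eta$ during the pulse and $h=0$ outside it, where
\begin{gather}
\eta=w+\ell,\qquad\ell=E_{X_t}\big[(0,a\,\theta_t^\perp\otimes\theta_t^\perp)-D_{X_t}w\big],\\
\label{w}
\dot w=\nu\nabla^2w-{\cal B},\qquad{\cal B}=B(u,\eta)+B(\eta,u)+\chi B(\eta,\eta),\qquad w(0)=0 .
\end{gather}
Then eq.~\ref{jet} holds with $\alpha=a\chi$. Equation~\ref{w} gives $F(u+h)-F(u)=\chi(\dot w+\nu\nabla^2\ell)$, so the nonlinear terms drop out of the extra force:
\begin{equation}
\label{force}
Q\gamma=\dot\chi\,\eta+\chi(\dot\ell-\nu\nabla^2\ell).
\end{equation}

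Since $s\ge4$, $H^{s-1}$ embeds in $C^1$ and $H^s$ in $C^2$. While $\|w\|_s\le a$, it follows that $\|\ell\|_{s+3}+\|\eta\|_s\le Ca$. By eq.~\ref{product}, $\|{\cal B}\|_{s-1}\le Ca(R+\|u\|_s)$. Therefore
$\frac d{dt}\|w\|_s^2+\nu\|w\|_{s+1}^2\le\nu^{-1}\|{\cal B}\|_{s-1}^2\le Ca^2\dot\psi/K$,
with $C$ independent of $K$. Fix $K\ge2C$. By continuity $w$ exists for the whole pulse, and
\begin{equation}
\label{wbound}
\|w\|_s^2+\nu\int\|w\|_{s+1}^2dt\le a^2/2 .
\end{equation}
Next, $|\dot X|+|\dot\theta|\le CU$, so
$\|\dot\ell\|_{s+1}\le C(aU+\|\dot w\|_{s-1})\le C(aU+\nu\|w\|_{s+1})$.
Also $|\dot\chi|\le2KU^2/\nu$. Equations~\ref{q} and \ref{force} then give $|\gamma|\le C\nu^{-1}U^2(a+\|w\|_{s+1})$. Using eq.~\ref{wbound} and $A=a\int_0^1\chi\,d\psi/\dot\psi$,
\begin{equation}
\label{cost}
\Gamma\le Ca^2\nu^{-3}U^4,\qquad c\,a\nu U^{-2}\le A\le a .
\end{equation}

The gain $A$ is linear in $a$ and the cost $\Gamma$ is quadratic. To exploit this without exponential moments of $\Gamma$, introduce the bounded variable
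\[
P=\frac2{1+e^L}=1-\tanh\frac L2\le1-\frac L2+\frac{L^2}4 .
\]
Conditionally on the past, $\langle L\rangle=\langle A\rangle-\frac12\langle\Gamma\rangle$ and $\langle L^2\rangle\le3\langle A^2+\Gamma+\frac14\Gamma^2\rangle$. If $a^2\nu^{-3}R^4\le1$, then eq.~\ref{cost}, the bound on $\langle U^8\rangle$ and Jensen's inequality give $\langle P\rangle\le1-ca\nu R^{-2}+Ca^2\nu^{-3}R^4$. The choice $a=c\nu^4R^{-6}$, with a small constant, yields
\begin{equation}
\label{P}
\langle P\rangle\le1-2\epsilon,\qquad\epsilon=c\,\nu^5R^{-8}.
\end{equation}
The last constant is taken small enough that $\kappa\equiv\epsilon/4t_*\le1$.

{\it Many pulses.} Return to the original time. Let $t_1$ be the first time at which $\|u\|_1\le G$, and $t_{i+1}$ the first such time not earlier than $t_i+2t_*$. Let ${\cal N}$ be the number of indices with $t_i\le T-2t_*$. For each of them a pulse $h_i$ is started at $t_i+t_*$, provided $\|u\|_s\le R$ at that moment. Let $L_i$ and $P_i$ belong to this pulse, with $L_i=0$ and $P_i=1$ if there is none.

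All pulses are computed from the unperturbed flow, and they do not overlap. Hence eq.~\ref{weight} applies to $h=\sum_{i\in I}h_i$ for each fixed set $I$ of indices $i\le T/2t_*$, with $L=\sum_{i\in I}L_i$. Averaging over all such sets gives $\langle\Phi/\prod_iP_i\rangle\le1$. By eqs.~\ref{smooth} and \ref{P}, the mean of $P_i$ given the past at $t_i$ is at most $e^{-\epsilon}$ whenever $t_i\le T-2t_*$. Successive conditioning gives $\langle e^{\epsilon{\cal N}}\prod_iP_i\rangle\le1$. The Cauchy--Schwarz inequality combines these two bounds into
\begin{equation}
\langle\sqrt\Phi\,e^{\epsilon{\cal N}/2}\rangle\le1 .
\end{equation}

Every time $t\le T-2t_*$ at which $\|u\|_1\le G$ lies in one of the ${\cal N}$ intervals $[t_i,t_i+2t_*]$. Since $2t_*\le T/4$, this implies $2t_*{\cal N}\ge\frac34T-G^{-2}\int_0^T\|u\|_1^2dt$. Equation~\ref{energy} and Jensen's inequality give $\langle e^{-\epsilon{\cal N}/2}\rangle\le e^{-\kappa T/4}$. Finally, by H\"older's inequality,
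\begin{equation}
\langle\sqrt\Phi\rangle^3\le\langle\sqrt\Phi\,e^{\epsilon{\cal N}/2}\rangle\,\langle\Phi\rangle\,\langle e^{-\epsilon{\cal N}/2}\rangle\le e^{-\kappa T/4}.
\end{equation}
This is eq.~\ref{main}, with $\sigma_0=\kappa/6=c\,\nu^{32s-26}$.

\section{Discussion}

The first consequence is for the entropy itself. By eq.~\ref{SJ} and Jensen's inequality, $\langle S\rangle\le2\ln\langle\sqrt J\rangle$, which proves eq.~\ref{head}. Equation~\ref{main} also shows that the decrease is not carried by rare events. The area of the region $n>1$, plus the fraction of floaters outside that region, is at most $\int d{\bf r}\sqrt n$. On average, all but a fraction $e^{-\sigma_0t/2}$ of the floaters therefore occupy a fraction at most $e^{-\sigma_0t/2}$ of the surface.

{\it Removing the cutoff.} Let $u$ solve the untruncated equation and be continuous in $H^s$ on $[0,t]$. Let $u_N$ start from $\Pi_Nu_0$ and be driven by the same noise. The noise cancels in the equation for $d_N=u_N-\Pi_Nu$, and eq.~\ref{product} gives
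\[
\frac d{dt}\|d_N\|_s^2\le\frac C\nu(\|u\|_s+\|d_N\|_s)^2(\|d_N\|_s+\|u-\Pi_Nu\|_s)^2 .
\]
The path of $u$ is compact in $H^s$, so $\|u-\Pi_Nu\|_s\to0$ uniformly. Since $d_N(0)=0$, Gronwall's inequality, used while $\|d_N\|_s\le1$, gives $u_N\to u$ uniformly in $H^s\subset C^2$. The matrices $M_t$ then converge, and Fatou's lemma completes the proof of Theorem 1.

{\it The steady state.} Theorem 2 uses the following standard form of Harris' theorem \cite{MSH,HM}. Suppose that a diffusion with generator ${\cal L}$ satisfies H\"ormander's bracket condition and can be steered between any two states in any positive time. Suppose also that ${\cal LV}\le-b{\cal V}+b'$, with $b>0$, for a function ${\cal V}\ge1$ with compact sublevel sets. Then there is a unique stationary law $\pi$. Uniformly over $|\varphi|\le{\cal V}$, the mean of $\varphi$ at time $t$ differs from $\pi(\varphi)$ by at most an exponentially decaying factor times the initial value of ${\cal V}$.

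These conditions hold for $(u,X)$ at finite $N$. The noise spans $H_N$, and its brackets with the drift have $X$ components $q_j{\bf v}_{e_j}(X)$, which span $\mathbb R^2$. Any smooth path of $u$ can be imposed. One may thus bring $u$ to zero, move the floater along any curve by taking $u=E_X(\dot X,0)$, and then bring $u$ to its target. The energy balance and concavity give the last condition for ${\cal V}=(1+\|u\|_0^2)^{1/2}$. The energy balance also gives $\pi({\cal V}^2)<\infty$.

At fixed $N$, $|\nabla_2{\bf v}|$ is bounded by a multiple of ${\cal V}$. The multiplicative ergodic theorem gives non-random exponents under $\pi$, with $\lambda_1+\lambda_2=\pi(\omega)$. The exponents are unaffected by an initial piece of trajectory, and every initial law tends to $\pi$ in total variation. They therefore exist and are the same for all initial states. By eq.~\ref{main}, $e^{\sigma t/2}(\sqrt{J_t}+\sqrt{\mu_2/\mu_1})$ is almost surely summable over integer $t$ for each $\sigma<\sigma_0$. This proves eq.~\ref{lyap}.

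For a stationary fluid, Harris' theorem shows that $\langle\dot S\rangle=\langle\omega(X_t,t)\rangle$ tends exponentially to $\pi(\omega)$. It also shows that $C_{div}$ decays exponentially, because $\langle\omega(X_0,0)\rangle=0$. The remaining step is that of FF. Let $X$ be the position at time $t$ of the floater that is at ${\bf r}$ at time $t'$, so that $\partial_{t'}X=-{\bf v}({\bf r},t')\cdot\nabla_{\bf r}X$. Integration by parts gives
\[
\partial_{t'}\int d{\bf r}\,\omega(X,t)=\int d{\bf r}\,\omega({\bf r},t')\,\omega(X,t).
\]
The integral on the left equals $\dot S(t)$ at $t'=0$ and vanishes at $t'=t$. Hence $\langle\dot S(t)\rangle=-\int_0^tC_{div}\,d\tau$, and Theorem 2 is proved.

{\it Gaussian flows.} The power of $\nu$ in $\sigma_0$ reflects worst-case regularity estimates, and is far too large for comparison with experiment. Equation~\ref{weight} itself is quantitatively accurate, as a Gaussian flow shows. Take a finite sum over nonzero wave vectors,
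\[
{\bf v}={\bf v}_{\rm inc}+\sum_{\bf k}\omega_{\bf k}\frac{\bf k}{k^2}\big(\xi_{\bf k}^{(1)}\sin{\bf k}\cdot{\bf r}-\xi_{\bf k}^{(2)}\cos{\bf k}\cdot{\bf r}\big).
\]
The $\xi_{\bf k}\in\mathbb R^2$ are independent stationary solutions of $d\xi_{\bf k}=-\xi_{\bf k}dt/\tau_{\bf k}+\sqrt{2/\tau_{\bf k}}\,dW_{\bf k}$. The field ${\bf v}_{\rm inc}$ is any independent, spatially smooth, incompressible flow with $\langle\max|{\bf v}_{\rm inc}|^2\rangle$ bounded in time. Let $\Omega_{\bf k}^2=t^{-1}\int_0^t\langle({\bf k}\cdot\dot X)^2\rangle dt'$. Then for $t\ge\max\tau_{\bf k}$,
\begin{equation}
\label{gauss}
\sum_{\bf k}\frac{\omega_{\bf k}^2\tau_{\bf k}(1-\tau_{\bf k}/t)^2}{1+\tau_{\bf k}^2\Omega_{\bf k}^2}\;\le\;-\frac{\langle S(t)\rangle}t\;\le\;\sum_{\bf k}\omega_{\bf k}^2\tau_{\bf k}\equiv\sigma_E .
\end{equation}
Here $\sigma_E$ is the Green--Kubo integral taken at a fixed point of the surface. At long times the two sides differ by a relative amount $O(\max\tau_{\bf k}^2)$ when the correlation times are short.

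For the lower bound, let $p_{\bf k}=(\cos{\bf k}\cdot X,\sin{\bf k}\cdot X)$, and add $b_{\bf k}(1-e^{-t'/\tau_{\bf k}})p_{\bf k}$ to $\xi_{\bf k}$ at time $t'$, with $b_{\bf k}\omega_{\bf k}\ge0$. The added velocity vanishes at $X$. This is all that eq.~\ref{weight} requires when $\Phi=J$, with $\alpha$ the added divergence. One finds $A\ge\sum b_{\bf k}\omega_{\bf k}(t-\tau_{\bf k})$ and $\frac12\langle\Gamma\rangle\le t\sum b_{\bf k}^2(1+\tau_{\bf k}^2\Omega_{\bf k}^2)/4\tau_{\bf k}$. Jensen's inequality in eq.~\ref{weight} gives $-\langle S\rangle\ge\langle A-\frac12\Gamma\rangle$, and it remains to maximize over the $b_{\bf k}$.

The upper bound uses a forward--backward decomposition in the manner of Lyons and Zheng \cite{LZ}. Let ${\cal I}=\sum\omega_{\bf k}\sqrt{2\tau_{\bf k}}\int_0^tp_{\bf k}\cdot dW_{\bf k}$. The time-reversed amplitudes obey the same equation with other Brownian motions. Let $\hat{\cal I}$ be the corresponding integral along the reversed path. Since $p_{\bf k}$ is differentiable in time, the integrals $\int p_{\bf k}\cdot d\xi_{\bf k}$ cancel in the sum, and ${\cal I}+\hat{\cal I}=2\ln J_t$. Under the probability weighted by $J_t$, the point $X_t$ is uniform and independent of the flow. There $\hat{\cal I}$ is an It\^o integral with quadratic variation $2\sigma_Et$, so $\langle J_te^{-\hat{\cal I}}\rangle=e^{\sigma_Et}$. Jensen's inequality gives $\langle{\cal I}-\ln J_t\rangle\le\sigma_Et$, and $\langle{\cal I}\rangle=0$.

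The lower bound can have the right order for slow flows too. Let ${\bf v}_{\rm inc}=0$, $k=k_0$, $\tau_{\bf k}=\tau$, and let $\sum\omega_{\bf k}^2{\bf k}\otimes{\bf k}$ be isotropic. Let $\sigma$ be any long-time limit point of $-\langle S\rangle/t$. Now ${\bf v}=-\nabla_2\omega/k_0^2$, so It\^o's formula gives $\frac d{dt}\langle\omega(X_t,t)\rangle=-\langle\dot S\rangle/\tau-k_0^2\langle|\dot X|^2\rangle$. The time average of $k_0^2\langle|\dot X|^2\rangle$ thus tends to $\sigma/\tau$. With the Kubo number ${\rm Ku}=\tau(\sum\omega_{\bf k}^2)^{1/2}$, convexity in eq.~\ref{gauss} gives $\sigma\tau(1+\sigma\tau/2)\ge{\rm Ku}^2$. Therefore
\begin{equation}
\sqrt{1+2{\rm Ku}^2}-1\le\sigma\tau\le\min\big({\rm Ku}^2,\ \tau\langle\max|\omega|\rangle\big).
\end{equation}
For these flows this proves the crossover from ${\rm Ku}^2$ to ${\rm Ku}$ that Gustavsson and Mehlig \cite{GM} found by approximate methods for a related spectrum.

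{\it Limitations.} The second inequality in eq.~\ref{lyap} shows that area elements become exponentially elongated, as the ribbons seen in \cite{BGC} suggest. The sign of $\lambda_1$ is not determined. The speed of convergence in eq.~\ref{FF} may depend on $N$, and nothing is asserted about the untruncated equation after a possible singularity. Forcing confined to large scales, surface waves and a finite field of view are not treated.

\section{Summary}

Floaters on a randomly forced Navier--Stokes fluid lose entropy at a rate bounded below by a power of the viscosity, however many modes are resolved. The bound holds at finite times, and it carries over to the untruncated equation for as long as the solution stays smooth. At each cutoff, the equality of the entropy rate, the Green--Kubo integral and the sum of the Lyapunov exponents follows from the dynamics, without the SRB assumption used to interpret the measurements. It remains open to show that the rate is of the order of the inverse Kolmogorov time.

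\begin{table}
\caption{Scales used in the proof of Theorem 1.}
\label{scales}
\begin{center}
\begin{tabular}{|l|l|l|}
\hline
Parameter & Expression & Order in $\nu$\\ \hline
Threshold $G$ for $\|u\|_1$ & $C/\nu$ & $\nu^{-1}$\\
Smoothing time $t_*$ & $c\nu^3/G^4$ & $\nu^7$\\
Threshold $R$ for $\|u\|_s$ & $CG(\nu t_*)^{-(s-1)/2}$ & $\nu^{3-4s}$\\
Pulse amplitude $a$ & $c\nu^4R^{-6}$ & $\nu^{24s-14}$\\
Gain per interval $\epsilon$ & $c\nu^5R^{-8}$ & $\nu^{32s-19}$\\
Rate $\sigma_0$ & $\epsilon/24t_*$ & $\nu^{32s-26}$\\ \hline
\end{tabular}
\end{center}
\end{table}

\end{document}
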